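\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Energy-supercritical NLS on compact surfaces]{The defocusing energy-supercritical NLS\\ on two-dimensional tori and Zoll surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $(i\partial_t+\Delta)u=(e^{4\pi|u|^2}-1)u$ is globally well-posed in $H^1$, at every energy, on rectangular two-dimensional tori and on Zoll surfaces, including the sphere. Smooth data give global smooth solutions, and every distributional solution that is bounded in $H^1$ is a strong solution. No symmetry, smallness, or a priori bound is assumed. The main tool is a Morawetz inequality that holds on a compact manifold. Its center is distributed according to a normalized power of a Littlewood--Paley piece of the solution, and it becomes coercive after summation over logarithmically many frequencies.
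\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent Let $M$ be a smooth compact Riemannian surface without boundary. This paper concerns large solutions $u:\R_t\times M\to\C$ of
\begin{equation}\label{nls}
\begin{cases}(i\partial_t+\Delta)u=F(u):=f(|u|^2)u,\\ u(0,x)=u_0(x),\end{cases}
\end{equation}
where the model case is $f(\rho)=e^{4\pi\rho}-1$. We allow any real $f\in C^1([0,\infty))$ such that
\begin{equation}\label{hyp}
0<f(\rho)\ \text{ and }\ f'(\rho)\le e^{C\rho}\ \text{ for large }\rho,\qquad \lim_{\rho\to\infty}\frac{\rho f'(\rho)}{f(\rho)}=\infty .
\end{equation}
Thus $F$ is defocusing at large amplitude, grows faster than any power, and has at most Gaussian growth. With $G(\rho)=\int_0^\rho f$, the conserved mass and energy are
$$\int_M|u|^2\,dx\quad\text{and}\quad H[u]=\int_M|\nabla u|^2+G(|u|^2)\,dx .$$
Since $G$ is bounded below, they control the $H^1$ norm.

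In two dimensions every power nonlinearity is energy-subcritical, and criticality is governed instead by the Moser--Trudinger inequality. For the model equation on $\R^2$, Colliander--Ibrahim--Majdoub--Masmoudi \cite{CIMM} call the problem \emph{subcritical}, \emph{critical}, or \emph{supercritical} according as $H[u_0]<1$, $H[u_0]=1$, or $H[u_0]>1$. They prove global well-posedness in the first two cases, and show that the flow fails to be uniformly continuous on large bounded subsets of $H^1$. We study the supercritical regime, with no upper bound on the energy.

We first fix the notion of solution.

\begin{definition}[Solution]\label{defsol}
A \emph{solution} to \eqref{nls} on an interval $I$ is a function $u\in C(I;H^1(M))$ such that $F(u)\in L^1_{loc}(I;H^1(M))$ and
$$u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds\quad\text{for all }t,t_0\in I.$$
A \emph{weak solution} on an open interval $I$ is a function $u\in L^\infty_{loc}(I;H^1(M))$ such that $F(u)\in L^1_{loc}(I\times M)$ and the equation holds in the sense of distributions.
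\end{definition}

The geometry enters only through one linear estimate. In the notation of Section~\ref{S2}, we assume that for some $q\in(4,\infty)$,
\begin{equation}\label{S}
\|e^{it\Delta}\psi_N\|_{L^q_{t,x}([0,1]\times M)}\lesssim N^{1-4/q}\|\psi_N\|_{L^2(M)}\quad\text{for all dyadic }N\geq1.
\end{equation}
This holds on every rectangular flat torus, rational or not, and on every Zoll surface, in particular on $\mathbb{S}^2$; see Lemma~\ref{examples}.

Our main results are as follows.

\begin{theorem}[Global regularity]\label{main}
Assume \eqref{hyp} and \eqref{S}. For every $u_0\in H^1(M)$ there is a unique global solution $u$ to \eqref{nls}. It conserves mass and energy, and the map $u_0\mapsto u$ is continuous from $H^1$ to $C([-T,T];H^1)$ for every $T$. If $u_0\in H^2$, then $u\in L^\infty_{loc}(\R;H^2)$. If $f$ and $u_0$ are smooth, then $u\in C^\infty(\R\times M)$.
\end{theorem}

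\begin{theorem}[Weak solutions]\label{weak}
Assume \eqref{hyp} and \eqref{S}. After modification on a null set of times, every weak solution is a solution. In particular, weak solutions conserve energy and are determined by their value at one time.
\end{theorem}

To place these theorems in context, we review what is known about the defocusing problem above the energy.

For power nonlinearities in dimensions $d\geq3$, the general large-data results are conditional. They assert that a solution which stays bounded in the critical Sobolev space is global and scatters. See Killip--Vi\c{s}an \cite{KV10} for $d\geq5$ and Miao--Murphy--Zheng \cite{MMZ} for $d=4$. Some such hypothesis is necessary. Smooth solutions were shown to blow up in certain dimensions $d\geq5$ by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}, and in dimensions three and four by Buck--Carballeira--G\'omez-Serrano--Shi \cite{BCGS}. On the twelve-dimensional torus, blowup can even be stable \cite{OAI}.

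For the exponential nonlinearity on $\R^2$, scattering is known in the subcritical regime \cite{Az,IMMN} and for radial data at the threshold \cite{BIP}. For the corresponding wave equation, Struwe \cite{St11,St13} proved global regularity at every energy. His arguments take place in light cones, for which \eqref{nls} offers no substitute. Majdoub--Masmoudi \cite{MM} studied weak-strong uniqueness for supercritical wave and Schr\"odinger equations. Note that Theorem~\ref{weak} assumes no energy inequality.

On compact surfaces, Burq--G\'erard--Tzvetkov \cite{BGT04} proved global well-posedness for all defocusing polynomial nonlinearities. The exponential equation was recently studied by Longmou-Moffo--Sy \cite{LMS} using probabilistic methods. We know of no earlier deterministic result for it at arbitrary energy. The large-data theorems for the energy-critical equation on $\mathbb{T}^3$ and $\mathbb{S}^3$ \cite{IP,PTW} use the Euclidean theorem of \cite{CKSTT08} as an input. Our proof uses no nonlinear Euclidean result and no concentration-compactness.

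\begin{remark}
Two natural extensions are not proved here. We cannot treat an arbitrary compact surface, because the Strichartz estimates of \cite{BGT04} lose too many derivatives. Nor can we treat growth such as $e^{|u|^3}$, because the proof needs a local theory for arbitrary data in $H^1$.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{main}}
The local theory holds for data of any size, with a lifespan that depends on the profile of the data. For the wave equation this was observed in \cite{IMM}. We write $B(\phi,\eta)$ for the closed ball in $H^1$.

\begin{theorem}[Local well-posedness]\label{lwp}
There exists $\eta_0>0$ with the following property. For each $\phi\in H^1$ and $0<\eta\le\eta_0$ there is $\tau>0$ such that any data in $B(\phi,\eta)$ at time $t_0$ generate a solution on $[t_0-\tau,t_0+\tau]$ with values in $B(\phi,3\eta)$. Solutions are unique and conserve mass and energy.
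\end{theorem}

The conservation laws do not control $\tau$, so Theorem~\ref{lwp} cannot simply be iterated. The main step is the following estimate, whose constants depend on $u$ only through its $H^1$ norm.

\begin{theorem}[Stability]\label{stab}
Let $w$ be a solution on a compact interval $I_0$, let $T\in I_0$, and let $E<\infty$. There exist $\tau,\mu_0>0$ with the following property. Suppose $u$ is a solution on a compact interval $J\subset I_0\cap[T-\tau,T+\tau]$ with $\|u\|_{L^\infty_tH^1_x}\le E$, and that $\|u(t_1)-w(t_1)\|_{L^2}<\mu_0/2$ for some $t_1\in J$. Then
$$\|u-w\|_{L^\infty_tL^2_x(J\times M)}\le2\|u(t_1)-w(t_1)\|_{L^2}.$$
\end{theorem}

Global existence follows quickly. If $u$ blew up at time $T$, we would let $w$ be the solution whose data at time $T$ is a weak limit of $u(t)$, and conclude that $u=w$ near $T$. The details are in Section~\ref{S6}.

The difficulty in Theorem~\ref{stab} is the region where $|u|$ is very large. There we can hope to estimate $F(u)$ only in $L^1_{t,x}$. In Section~\ref{S4} we prove a long-time Strichartz estimate with such a source. Estimates of this kind were introduced by Dodson \cite{Do}, and our pairing of one with a frequency-localized Morawetz inequality follows \cite{Do,MMZ}.

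The Morawetz inequality is proved in Section~\ref{S5}. It uses the weight of Lin--Strauss \cite{LS}, smoothed at scale $1/N$ and averaged over centers, as in the interaction Morawetz inequality of \cite{CKSTT04,CKSTT08}. However, we average against a normalized version of $|u_N|^q$ rather than against the mass density. This density is integrable in time by \eqref{S}. As a result we can afford both the motion of the center and the failure of convexity that is unavoidable on a compact manifold.

At a single frequency the resulting inequality is not coercive. But in two dimensions, a function that is bounded in $H^1$ can reach amplitude $A$ only if $\gtrsim A^2$ dyadic frequencies contribute. After summing over frequencies, the main term is at least a multiple of $A|F(u)|$, while the principal error is $O(A^{2/3}|F(u)|)$. This gap closes the argument.

Finally, in Section~\ref{S7} we deduce Theorem~\ref{weak} from Theorem~\ref{main} and the Baire category theorem.

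\section{Notation and useful lemmas}\label{S2}
\subsection{Some notation}
We write $X\lesssim Y$ for $X\le CY$. Constants may always depend on $M$, $f$, and $q$. We abbreviate $\|\cdot\|_{L^r(M)}$ to $\|\cdot\|_r$ and denote the Riemannian distance by $d(x,y)$. The letters $K,L,N,R$ stand for dyadic numbers $\geq1$.

\subsection{Basic harmonic analysis}
Fix a smooth even function $0\le\varphi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. We set
$$\psi_{\le N}=P_{\le N}\psi=\varphi(\sqrt{-\Delta}/N)\psi,\qquad \psi_{>N}=P_{>N}\psi=\psi-\psi_{\le N},$$
together with $\psi_1=\psi_{\le1}$ and $\psi_N=P_N\psi=\psi_{\le N}-\psi_{\le N/2}$ for $N\geq2$. The kernel of $P_{\le N}$ satisfies the standard bounds
\begin{equation}\label{kernel}
|\nabla_x^jP_{\le N}(x,y)|\lesssim N^{2+j}(1+Nd(x,y))^{-10},\qquad j=0,1,2;
\end{equation}
see for example \cite[Section~2]{BGT04}. These give the usual Bernstein estimates. In particular, $\|\psi_N\|_\infty\lesssim\|\psi_N\|_{H^1}$ and $\|P_{\le N}\psi\|_2\lesssim N\|\psi\|_1$. Summing over frequencies, we obtain
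\begin{equation}\label{low}
\|\psi_{\le N}\|_\infty\lesssim(\log 2N)^{1/2}\|\psi\|_{H^1},\qquad \|\nabla\psi_{\le N}\|_\infty\lesssim N\|\psi\|_{H^1}.
\end{equation}
Since $|\varphi(s)-e^{-s^2}|\lesssim\min(s^2,s^{-2})$, the same summation gives
\begin{equation}\label{heat}
\|\psi_{\le N}-e^{N^{-2}\Delta}\psi\|_\infty\lesssim\sum_K\min(K/N,N/K)^2\|\psi\|_{H^1}\lesssim\|\psi\|_{H^1}.
\end{equation}
Writing $\psi_N=P_{\le2N}\psi_N$ and using \eqref{kernel} and H\"older, we also get
\begin{equation}\label{locconst}
|\psi_N(x)|^q\lesssim N^2\int_M(1+Nd(x,y))^{-10}|\psi_N(y)|^q\,dy.
\end{equation}

Trudinger's inequality \cite{Tr} states that $\int_Me^{c|\psi|^2}\lesssim1$ when $\|\psi\|_{H^1}\le1$, for some $c>0$. Splitting $\psi=\psi_{\le R}+\psi_{>R}$, we see that for every $B$, the integral $\int_Me^{B|\psi|^2}$ is bounded on compact subsets of $H^1$. Consequently the energy is continuous on $H^1$.

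Next we record an inequality of Brezis--Gallouet type \cite{BG}. Define
$$[\psi]:=\sum_NN^{1/q}\|\psi_N\|_\infty,\qquad \omega_R(\psi):=\Big(\sum_{N>R}\|\psi_N\|_{H^1}^2\Big)^{1/2}.$$
The seminorm $\omega_R$ is invariant under $e^{it\Delta}$ and is $O(\|\psi\|_{H^1})$. It tends to zero as $R\to\infty$, uniformly on compact subsets of $H^1$.

\begin{lemma}[Logarithmic inequality]\label{loglemma}
For each $B>0$ there is $\eta(B)>0$ such that if $\|\psi\|_{H^1}\le E$ and $\omega_R(\psi)\le\eta(B)$, then
$$e^{B\|\psi\|_\infty^2}\lesssim_{B,E,R}2+[\psi].$$
\end{lemma}
\begin{proof}
By Bernstein and Cauchy--Schwarz, for $L>R$ we have
\begin{equation}\label{logsum}
\|\psi_{\le L}\|_\infty\lesssim RE+\omega_R(\psi)(\log(L/R))^{1/2}.
\end{equation}
Also $\|\psi_{>L}\|_\infty\le L^{-1/q}[\psi]$. Choosing $L\sim R(2+[\psi])^q$ gives
$$\|\psi\|_\infty^2\le C(R,E)+C\omega_R(\psi)^2\log(2+[\psi]),$$
and the claim follows.
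\end{proof}

\subsection{Strichartz estimates}
\begin{lemma}\label{examples}
The estimate \eqref{S} holds with $q=6$ on $\R^2/(\ell_1\Z\times\ell_2\Z)$ for any $\ell_1,\ell_2>0$, and on any Zoll surface.
\end{lemma}
\begin{proof}
On tori, \eqref{S} holds for all $q>4$. This is due to Bourgain \cite{Bo93} for the square torus and to Killip--Vi\c{s}an \cite{KV16} in general.

For Zoll surfaces we recall the argument of \cite{BGT05,He}. Normalize the geodesics to have length $2\pi$. There is an integer $\alpha\geq0$ such that each eigenvalue of $-\Delta$ is within $O(1)$ of $(l+\alpha/4)^2$ for some integer $l\geq0$; see \cite{CdV}. Assign each eigenvalue to one such $l$, and let $\Pi_l$ be the corresponding spectral projections. Put $\mathcal{L}=\sum_l(l+\alpha/4)^2\Pi_l$. We use the estimates
$$\Big\|\sum_{0\le n\le N}c_ne^{in^2t}\Big\|_{L^6(0,2\pi)}\lesssim N^{1/6}\|c\|_{\ell^2},\qquad\|\Pi_l\psi\|_6\lesssim(1+l)^{1/6}\|\Pi_l\psi\|_2$$
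of Bourgain \cite{Bo89} and Sogge \cite{So}. Applying the first in $t$, then Minkowski's inequality, and then the second in $x$, we obtain \eqref{S} for $e^{-it\mathcal{L}}$. Since $\Delta+\mathcal{L}$ is bounded on $L^2$ and commutes with $\Delta$, the Duhamel formula gives \eqref{S} for $e^{it\Delta}$.
\end{proof}

Suppose $(i\partial_t+\Delta)u=\mathcal{N}$ on an interval $J\ni t_0$ with $|J|\le1$. By \eqref{S} and Minkowski's inequality,
\begin{equation}\label{str}
\|u_N\|_{L^q_{t,x}}\lesssim N^{1-4/q}\big(\|u_N(t_0)\|_2+\|P_N\mathcal{N}\|_{L^1_tL^2_x}\big).
\end{equation}
Since $\|u_N\|_\infty\lesssim N^{2/q}\|u_N\|_q$, it follows that
\begin{equation}\label{str2}
\big\|[u]\big\|_{L^q_t}+\sup_NN^{4/q}\|u_N\|_{L^q_{t,x}}\lesssim\|u(t_0)\|_{H^1}+\|\mathcal{N}\|_{L^1_tH^1_x}.
\end{equation}

\subsection{The nonlinearity}
By \eqref{hyp}, we may fix $C_0>0$ so that
\begin{equation}\label{growth}
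(1+|z|)|F(z)|+|DF(z)|\lesssim e^{C_0|z|^2}.
\end{equation}
For large $\lambda$ we split $F=F_\lambda+F^\lambda$, where
$$F_\lambda(z):=f(\min(|z|^2,\lambda^2))z,\qquad F^\lambda(z):=f^\lambda(|z|^2)z.$$
Here $f^\lambda(\rho)=f(\rho)-f(\lambda^2)$ for $\rho\geq\lambda^2$, and $f^\lambda(\rho)=0$ otherwise. We also put $G^\lambda(z):=\int_0^{|z|^2}f^\lambda$.

\begin{lemma}\label{nonlin}
Let $\lambda$ be sufficiently large and let $\delta(\lambda):=\sup_{\rho\geq\lambda^2}f(\rho)/(\rho f'(\rho))$, so that $\delta(\lambda)\to0$ as $\lambda\to\infty$. Then:
\begin{enumerate}
\item $F_\lambda$ is Lipschitz, with $|DF_\lambda(z)|\lesssim e^{C_0\min(|z|,\lambda)^2}$.
\item $|F^\lambda|\le|F|$, and $|F^\lambda(z)|\geq\frac12|F(z)|$ when $|z|\geq2\lambda$.
\item $G^\lambda(z)$ is a convex nondecreasing function of $|z|$, with derivative $2|F^\lambda(z)|$.
\item $0\le G^\lambda(z)\le\delta(\lambda)|z||F^\lambda(z)|$.
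\end{enumerate}
\end{lemma}
\begin{proof}
For $\rho\geq\lambda^2$ the functions $f(\rho)$ and $f(\rho)/\rho$ are positive and increasing. Together with \eqref{growth}, this gives (1)--(3). For (4), note that $f^\lambda(s)\le f(s)\le\delta(\lambda)\rho f'(s)$ when $\lambda^2\le s\le\rho$, and integrate in $s$.
\end{proof}

\section{The local theory}\label{S3}
We begin with two properties that every solution has automatically.

\begin{lemma}\label{reg}
Let $w$ be a solution on a compact interval $J$. Then
\begin{equation}\label{wreg}
\int_Je^{B\|w(t)\|_\infty^2}\,dt<\infty\quad\text{for every }B,\qquad\lim_{N\to\infty}\frac{\|w_{\le N}\|_{L^\infty_{t,x}}}{(\log N)^{1/2}}=0.
\end{equation}
\end{lemma}
\begin{proof}
The orbit of $w$ is compact in $H^1$, so $\sup_t\omega_R(w(t))\to0$ as $R\to\infty$. The first claim follows from Lemma~\ref{loglemma} and \eqref{str2}. The second follows from \eqref{logsum}.
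\end{proof}

\begin{proof}[Proof of Theorem~\ref{lwp}]
Take $t_0=0$ and $u_0\in B(\phi,\eta)$, and choose $R$ with $\omega_R(\phi)\le\eta$. Consider the functions $u$ on $[-\tau,\tau]\times M$ such that
$$\|u-e^{it\Delta}u_0\|_{L^\infty_tH^1_x}\le\eta,\qquad\big\|[u]\big\|_{L^q_t}\le C(1+\|\phi\|_{H^1}),$$
with $C$ large. They form a complete metric space under the $L^\infty_tL^2_x$ norm.

Such $u$ satisfy $\omega_R(u(t))\lesssim\eta$. If $\eta_0$ is small, Lemma~\ref{loglemma} therefore gives
$$\int_{-\tau}^\tau e^{C_0\|u\|_\infty^2}\,dt\lesssim_{\phi,R}\tau^{1-1/q}.$$
By \eqref{growth}, this integral controls both $\|F(u)\|_{L^1_tH^1_x}$ and the Lipschitz constant of $F:L^\infty_tL^2_x\to L^1_tL^2_x$. In view of \eqref{str2}, the Duhamel map is a contraction of our space for small $\tau$. Its fixed point is a solution. It takes values in $B(\phi,3\eta)$ once $\|e^{it\Delta}\phi-\phi\|_{H^1}\le\eta$ for $|t|\le\tau$.

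For any two solutions, Gronwall's inequality gives
\begin{equation}\label{gron}
\|u(t)-w(t)\|_2\le\|u(0)-w(0)\|_2\exp\Big(C\Big|\int_0^te^{C_0\|u\|_\infty^2}+e^{C_0\|w\|_\infty^2}\,ds\Big|\Big).
\end{equation}
Uniqueness now follows from Lemma~\ref{reg}.

Conservation of mass is immediate. For the energy, we have
$$\frac{d}{dt}\|\nabla u\|_2^2=2\Im\int\nabla F(u)\cdot\nabla\bar u=-\frac{d}{dt}\int G(|u|^2).$$
To justify this, compute with $u_{\le N}$ and let $N\to\infty$. Indeed, for almost every $t$ we have $F(u_{\le N})\rightharpoonup F(u)$ in $H^1$ and $\partial_tu_{\le N}\to\partial_tu$ in $H^{-1}$, and \eqref{wreg} supplies an integrable majorant.
\end{proof}

\section{Long-time Strichartz estimates}\label{S4}
In this section and the next, $u$ is a solution on a compact interval $J$ with
$$|J|\le1,\qquad\|u\|_{L^\infty_tH^1_x(J\times M)}\le E,$$
and $N_0$ is a large dyadic number. Implicit constants may depend on $E$, but not otherwise on $u$, $J$, or $N_0$.

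At frequency $N\geq N_0$ we split the nonlinearity at the height
$$\lambda_N:=\Big(\frac{\log N}{4C_0}\Big)^{1/2},\qquad\text{so that}\qquad e^{C_0\lambda_N^2}=N^{1/4}.$$
We write $\lambda:=\lambda_{N_0}$. The two parts of the nonlinearity are measured by
$$\kappa_N(t):=\|F^{\lambda_N}(u)\|_1,\qquad\gamma_N(t):=\|P_{>N/4}F_{\lambda_N}(u)\|_2,\qquad\sigma_N:=\kappa_N+N^{-1}\gamma_N.$$
We also define
$$p(t):=\int_{\{|u|\geq\lambda\}}|u||F(u)|\,dx,\qquad\PP:=\int_Jp\,dt,\qquad\Gamma:=\sum_{N\geq N_0}N^{-1}\int_J\gamma_N\,dt.$$
The quantity $\PP$ is finite by Lemma~\ref{reg}. The quantity $\Gamma$ is finite because $\gamma_N\lesssim N^{-3/4}$, by Lemma~\ref{nonlin}(1). Bernstein's inequality gives
\begin{equation}\label{source}
\|P_NF(u)\|_2+N^2\|\Delta^{-1}P_{>N/4}F(u)\|_2\lesssim N\sigma_N.
\end{equation}

To track the energy near frequency $N$, we use the envelope
$$\eps_N(t):=\frac{N_0}{N}+N^3\|\Delta^{-1}u_{>N/4}(t)\|_2.$$

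\begin{lemma}[Properties of the envelope]\label{env}
For $t\in J$ and $N\geq N_0$,
\begin{equation}\label{env1}
\sum_{K\geq N_0}\eps_K^2\lesssim1,\qquad\|u_N\|_2\lesssim N^{-1}\eps_N,\qquad\|u_{>N}\|_2\lesssim N^{-1}\eps_N^{1/3}.
\end{equation}
Moreover, $\eps_N$ is absolutely continuous and $|\eps_N'|\le C_1N^2\sigma_N$ for a constant $C_1$.
\end{lemma}
\begin{proof}
The first two bounds follow from the spectral theorem, using $\sum_{K\le4s}K^6\lesssim s^6$ for the first. The third follows from
$$\|u_{>N}\|_2\le\|\Delta^{-1}u_{>N}\|_2^{1/3}\|\nabla u_{>N}\|_2^{2/3}.$$
For the last claim, note that $\Delta^{-1}u_{>N/4}$ solves the linear Schr\"odinger equation with source $\Delta^{-1}P_{>N/4}F(u)$, and apply \eqref{source}.
\end{proof}

\begin{theorem}[Long-time Strichartz estimate]\label{lts}
For $N\geq N_0$ we have
\begin{equation}\label{lts1}
\int_JN^2\eps_N^{7/3-q}\|u_N\|_q^q\,dt\lesssim N^{-2}+\int_J\eps_N^{4/3}\sigma_N\,dt
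\end{equation}
and
\begin{equation}\label{lts2}
\|u_{>N}\|_{L^q_{t,x}(J\times M)}^q\lesssim N^{-2}\big(N_0^{-2}+\Gamma+\PP\big).
\end{equation}
\end{theorem}
\begin{proof}
Divide $J$ into consecutive intervals $J_k=[t_k,t_{k+1}]$ such that
$$2C_1N^2\int_{J_k}\sigma_N\,dt=\eps_N(t_k),$$
except that on the last interval we only require $\le$. There are finitely many intervals, because $\eps_N\geq N_0/N$ and $\sigma_N$ is integrable.

By Lemma~\ref{env}, $\eps_N\sim\eps_N(t_k)$ on $J_k$. Then \eqref{str} and \eqref{source} give
$$\|u_N\|_{L^q_{t,x}(J_k\times M)}\lesssim N^{-4/q}\eps_N(t_k).$$
So $J_k$ contributes $O(N^{-2}\eps_N(t_k)^{7/3})$ to the left side of \eqref{lts1}. On the last interval this is $O(N^{-2})$. On each of the others it is comparable to $\int_{J_k}\eps_N^{4/3}\sigma_N\,dt$. This proves \eqref{lts1}.

Since $\eps_K\lesssim1$ and $\kappa_K\le p$, it follows that
$$\|u_K\|_{L^q_{t,x}}^q\lesssim K^{-2}(N_0^{-2}+\Gamma+\PP)\quad\text{for }K\geq N_0.$$
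Taking $q$-th roots and summing over $K>N$ gives \eqref{lts2}.
\end{proof}

\section{The frequency-localized Morawetz inequality}\label{S5}
We keep the notation of Section~\ref{S4}. The goal of this section is to control $\PP$ when the low frequencies of $u$ stay well below the height $\lambda$.

\begin{theorem}[Frequency-localized Morawetz inequality]\label{mor}
Suppose that $N_0$ is sufficiently large depending on $E$, and that
\begin{equation}\label{base}
\|u_{\le N_0}\|_{L^\infty_{t,x}(J\times M)}\le\lambda/4.
\end{equation}
Then $\PP\lesssim N_0^{-2}+\Gamma$.
\end{theorem}

The proof rests on the following estimate at a single frequency.

\begin{proposition}\label{single}
For $N\geq N_0$,
\begin{equation}\label{single1}
\begin{split}
\int_J\int_M\eps_N^{2-q}&|u_N|^q\,|F^{\lambda_N}(u)|\,\big(|u|-|u_{\le N}|\big)_+\,dx\,dt\\
&\lesssim N^{-2}+\int_J\eps_N^{4/3}\sigma_N\,dt+\big(\delta(\lambda)+N_0^{-1}\big)\int_J\eps_N^2\,p\,dt.
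\end{split}
\end{equation}
\end{proposition}

We first show how Proposition~\ref{single} implies the theorem.

\begin{proof}[Proof of Theorem~\ref{mor}]
We sum \eqref{single1} over $N\geq N_0$, beginning with the right side. At a given point, $F^{\lambda_N}(u)$ vanishes unless $N\le e^{4C_0|u|^2}$. There are $O(|u|^2)$ such dyadic $N$. By H\"older and \eqref{env1}, the sum of $\eps_N^{4/3}$ over these $N$ is $O(|u|^{2/3})$. Hence
$$\sum_{N\geq N_0}\eps_N^{4/3}\kappa_N\lesssim\int_{\{|u|\geq\lambda\}}|u|^{2/3}|F(u)|\,dx\le\lambda^{-1/3}p.$$
Using \eqref{env1} again, we see that the sum of the right sides of \eqref{single1} is
\begin{equation}\label{rhs}
\lesssim N_0^{-2}+\Gamma+\big(\lambda^{-1/3}+\delta(\lambda)+N_0^{-1}\big)\PP.
\end{equation}

Now consider a point $(t,x)$ at which $A:=|u(t,x)|\geq\lambda$. Let $L=L(t,x)$ be the largest dyadic number not exceeding $\max(N_0,e^{C_0A^2})$. We call the point \emph{good} if $|u_{>L}(t,x)|\le A/4$, and \emph{bad} otherwise.

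\emph{Bad points.} At a bad point, $|u_{>L}|\geq1$ and $|u||F(u)|\lesssim e^{C_0A^2}\lesssim L$. By Chebyshev's inequality and \eqref{lts2},
\begin{equation}\label{bad}
\iint_{\text{bad}}|u||F(u)|\lesssim\sum_{L\geq N_0}L\,\|u_{>L}\|_{L^q_{t,x}}^q\lesssim N_0^{-1}\big(N_0^{-2}+\Gamma+\PP\big).
\end{equation}

\emph{Good points.} At a good point, $|u_{\le L}|\geq3A/4$, whereas $|u_{\le N_0}|\le A/4$ by \eqref{base}. Thus $L>N_0$, and so $L\le e^{C_0A^2}$. Let $N_1\le L$ be the first dyadic number above $N_0$ with $|u_{\le N_1}|>A/2$. Let $\mathcal{D}$ be the set of dyadic $N$ with $N_0<N<N_1$. Then $\#\mathcal{D}\lesssim A^2$.

For $N\in\mathcal{D}$ we have $\lambda_N\le A/2$. By Lemma~\ref{nonlin}(2) and the choice of $N_1$,
$$|F^{\lambda_N}(u)|\big(|u|-|u_{\le N}|\big)_+\geq\tfrac14A|F(u)|.$$
Since $\|u_{N_1}\|_\infty\lesssim1$ and $A\geq\lambda$ is large, we also have
$$\sum_{N\in\mathcal{D}}|u_N|\geq|u_{\le N_1}|-|u_{\le N_0}|-|u_{N_1}|\geq A/8.$$
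On the other hand, H\"older's inequality gives
$$\sum_{N\in\mathcal{D}}|u_N|\le\Big(\sum_{N\in\mathcal{D}}\eps_N^{2-q}|u_N|^q\Big)^{\frac1q}\Big(\sum_{N\in\mathcal{D}}\eps_N^2\Big)^{\frac12-\frac1q}(\#\mathcal{D})^{\frac12}.$$
The last two factors together are $O(A)$. Therefore $\sum_{N\in\mathcal{D}}\eps_N^{2-q}|u_N|^q\gtrsim1$.

Thus at every good point, the sum over $N$ of the integrands on the left of \eqref{single1} is $\gtrsim|u||F(u)|$. These integrands are nonnegative everywhere, so the contribution of the good points to $\PP$ is bounded by \eqref{rhs}.

We now add \eqref{bad}. The coefficient of $\PP$ on the right tends to zero as $N_0\to\infty$. Since $\PP$ is finite, that term can be absorbed into the left side.
\end{proof}

It remains to prove Proposition~\ref{single}. We first construct the weight.

\begin{lemma}[The weight]\label{weight}
There are smooth real functions $a_N(x,y)$ on $M\times M$ and a constant $C_2$ such that, with all derivatives taken in $x$,
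\begin{gather*}
|\nabla^ka_N|\lesssim N^{k-1}\quad(1\le k\le4),\qquad\Hess a_N\geq-C_2,\\
\Delta a_N+C_2\geq\tfrac12\big(N^{-2}+d(x,y)^2\big)^{-1/2}.
\end{gather*}
\end{lemma}
\begin{proof}
Write $r=d(x,y)$ and let $g$ be the metric. Fix $r_0$ below the injectivity radius and so small that $\Hess r\geq\frac1{2r}(g-dr^2)$ for $0<r<r_0$. Let
$$a_N=\varphi(4r/r_0)(N^{-2}+r^2)^{1/2}.$$
The derivative bounds are clear in normal coordinates centered at $y$. For $r\le r_0/4$, the function $(N^{-2}+r^2)^{1/2}$ is increasing and convex in $r$. Hence in this region
$$\Hess a_N\geq\tfrac12(N^{-2}+r^2)^{-1/2}(g-dr^2)\geq0,$$
and taking the trace bounds $\Delta a_N$ from below. For $r\geq r_0/4$, all derivatives of $a_N$ and the function $(N^{-2}+r^2)^{-1/2}$ are $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{single}]
We fix $N$ and drop it from $\eps_N$, $\sigma_N$, and $\kappa_N$. We abbreviate
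$$h=u_{>N},\qquad b=u_{\le N},\qquad F^\sharp=F^{\lambda_N}(u),\qquad G^\sharp=G^{\lambda_N}(u).$$

\emph{Step 1: The density of centers.} Let
$$\rho(t,y):=\eps^{2-q}|u_N(t,y)|^q,\qquad m(t):=\|\rho(t)\|_1.$$
By Bernstein and \eqref{env1}, $\|u_N\|_r\lesssim N^{-2/r}\eps$ for $2\le r\le\infty$. In particular,
\begin{equation}\label{m}
N^2m\lesssim\eps^2\lesssim1.
\end{equation}
Using the equation for $u_N$, \eqref{source}, and Lemma~\ref{env}, we find
\begin{align}
\|\partial_t\rho\|_1&\lesssim\eps^{2-q}\Big(\|u_N\|_q^{q-1}\|\Delta u_N\|_q+\|u_N\|_{2q-2}^{q-1}\|P_NF(u)\|_2\Big)+\frac{|\eps'|}{\eps}m\nonumber\\
&\lesssim N^2m+\eps\sigma.\label{rhot}
\end{align}

Call a function of time \emph{admissible} if its absolute value is
$$\lesssim N^2m\,\eps^{1/3}+\eps^{4/3}\sigma+\big(\delta(\lambda)+N_0^{-1}\big)\eps^2p.$$
By \eqref{lts1}, the integral over $J$ of an admissible function is bounded by the right side of \eqref{single1}. Note that $\eps^2\sigma$ is admissible. So is $Nm$, since $\eps\geq N^{-1}$.

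\emph{Step 2: The Morawetz identity.} Define
$$\Phi(t,x):=N\int_Ma_N(x,y)\rho(t,y)\,dy,\qquad X:=\nabla\Phi,\qquad W:=\Delta\Phi.$$
Lemma~\ref{weight} and \eqref{rhot} give
\begin{equation}\label{X}
\begin{gathered}
\|X\|_\infty\lesssim Nm,\qquad\|W\|_\infty\lesssim N^2m,\qquad\|\Delta W\|_\infty\lesssim N^4m,\\
\|\partial_tX\|_\infty\lesssim N^3m+N\eps\sigma,\qquad\Hess\Phi\geq-C_2Nm.
\end{gathered}
\end{equation}
By Lemma~\ref{weight}, \eqref{locconst}, and \eqref{m}, the function $\widetilde W:=W+C_2Nm$ satisfies
\begin{equation}\label{W}
0\le\rho\lesssim\widetilde W\lesssim\eps^2.
\end{equation}

Our Morawetz action is
$$\mathcal{A}(t):=\int_MX\cdot\Im(\bar h\nabla h)\,dx.$$
By \eqref{env1}, \eqref{m}, and \eqref{X}, we have $|\mathcal{A}|\lesssim N^{-2}$. The function $h$ solves $(i\partial_t+\Delta)h=\mathcal{N}:=P_{>N}F(u)$, so the usual virial computation gives
\begin{align}
\mathcal{A}'={}&\int\partial_tX\cdot\Im(\bar h\nabla h)-\frac12\int\Delta W\,|h|^2\label{id1}\\
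&+2\int\Hess\Phi(\nabla h,\nabla\bar h)\label{id2}\\
&+\int2\Re\big(\bar{\mathcal{N}}\,X\cdot\nabla h\big)+W\Re(\bar h\mathcal{N}).\label{id3}
\end{align}
To justify the integrated form of this identity, apply it to $P_{\le R}h$ and let $R\to\infty$. This is legitimate because $h\in C_tH^1_x$ and $\mathcal{N}\in L^1_tL^2_x$.

\emph{Step 3: The linear terms.} By \eqref{env1} and \eqref{X}, the two terms in \eqref{id1} are bounded by a multiple of
$$\big(N^3m+N\eps\sigma\big)N^{-1}\eps^{1/3}+N^4m\cdot N^{-2}\eps^{2/3},$$
which is admissible. The term \eqref{id2} is bounded below by $-CNm$, which is also admissible.

\emph{Step 4: The nonlinear term.} We write
$$\mathcal{N}=F^\sharp+\mathcal{R},\qquad\mathcal{R}:=-P_{\le N}F^\sharp+P_{>N}F_{\lambda_N}(u).$$
Then $\|\mathcal{R}\|_2\lesssim N\sigma$. The contribution of $\mathcal{R}$ to \eqref{id3} is
$$\lesssim N\sigma\big(\|X\|_\infty\|\nabla h\|_2+\|W\|_\infty\|h\|_2\big)\lesssim N^2m\,\sigma\lesssim\eps^2\sigma.$$
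For $F^\sharp$, we use $2\Re(\bar F^\sharp\nabla u)=\nabla G^\sharp$ and integrate by parts. Its contribution equals
\begin{equation}\label{three}
\int\widetilde W\big(\Re(\bar hF^\sharp)-G^\sharp\big)-C_2Nm\int\big(\Re(\bar hF^\sharp)-G^\sharp\big)-2\Re\int\bar F^\sharp X\cdot\nabla b.
\end{equation}

By \eqref{low}, the third term in \eqref{three} is $O(N^2m\,\kappa)=O(\eps^2\sigma)$. On the support of $F^\sharp$, \eqref{low} gives $|b|\lesssim\lambda_N\le|u|$, and hence $|h|\lesssim|u|$. So the second term in \eqref{three} is $O(Nm\,p)=O(N_0^{-1}\eps^2p)$. By \eqref{W} and Lemma~\ref{nonlin}(4), we have $\int\widetilde WG^\sharp\lesssim\delta(\lambda)\eps^2p$. All three of these quantities are admissible.

We are left with $\int\widetilde W\Re(\bar hF^\sharp)$. Since $F^\sharp$ is a nonnegative multiple of $u$,
\begin{equation}\label{sign}
\Re(\bar hF^\sharp)\geq|F^\sharp|\big(|u|-|b|\big)=|F^\sharp|\big(|u|-|b|\big)_+-|F^\sharp|\big(|b|-|u|\big)_+.
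\end{equation}
To estimate the negative part, put $\tilde b=e^{N^{-2}\Delta}u$. By \eqref{heat} and the convexity in Lemma~\ref{nonlin}(3),
$$|F^\sharp|\big(|b|-|u|\big)_+\le C|F^\sharp|+|F^\sharp|\big(|\tilde b|-|u|\big)_+\le C|F^\sharp|+\tfrac12G^{\lambda_N}(\tilde b).$$
The heat kernel is positive, symmetric, and has integral one. Jensen's inequality therefore gives
$$\int G^{\lambda_N}(\tilde b)\le\int G^\sharp\le\delta(\lambda)p.$$
By \eqref{W}, the negative part in \eqref{sign} contributes $O(\eps^2\kappa+\delta(\lambda)\eps^2p)$, which is admissible.

\emph{Step 5: Conclusion.} We have shown that
$$\int_M\widetilde W|F^\sharp|\big(|u|-|b|\big)_+\,dx\le\mathcal{A}'+\text{an admissible function}.$$
Integrating over $J$ and using $|\mathcal{A}|\lesssim N^{-2}$ and \eqref{W}, we obtain \eqref{single1}.
\end{proof}

\section{The blowup scenario}\label{S6}
In this section we prove the stability estimate and then use it to rule out blowup.

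\begin{proof}[Proof of Theorem~\ref{stab}]
Put $v=u-w$ and $\mu=\|v\|_{L^\infty_tL^2_x(J\times M)}$. By a continuity argument in $J$, it suffices to show that
$$\mu\le\mu_0\quad\text{implies}\quad\mu\le2\|v(t_1)\|_2.$$
We may assume $\mu>0$. In this proof, implicit constants may depend on $E$ and $w$. They do not depend on the large parameter $\Lambda$, which is chosen at the end. The numbers $\tau\le1/2$ and $\mu_0$ will be small depending on $\Lambda$.

\emph{Step 1: Choice of frequency.} Choose $N_0$ so that $\Lambda\le N_0\mu<2\Lambda$. By Bernstein,
$$\|v_{\le N_0}\|_{L^\infty_{t,x}}\le C_3\Lambda$$
for a constant $C_3$. If $\mu_0$ is small, then $N_0$ is large enough for Theorem~\ref{mor}, and $\Lambda\le N_0^{1/4}$. Moreover, \eqref{base} holds by the second part of \eqref{wreg}. Theorem~\ref{mor} then gives
\begin{equation}\label{P}
\PP\lesssim N_0^{-2}+\Gamma.
\end{equation}
By \eqref{str2}, $\|w_{>N_0}\|_{L^q_{t,x}}^q\lesssim N_0^{-4}$. Combining this with \eqref{lts2} and \eqref{P}, we get
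\begin{equation}\label{vq}
\|v_{>N_0}\|_{L^q_{t,x}}^q\lesssim N_0^{-2}\big(N_0^{-2}+\Gamma\big).
\end{equation}

\emph{Step 2: The truncated nonlinearity.} By the first part of \eqref{wreg}, we may choose $\tau$ so that
$$\int_{I_0\cap[T-\tau,T+\tau]}\exp\big(C_0(\|w\|_\infty+C_3\Lambda+1)^2\big)\,dt\le\Lambda^{-1}.$$
Where $|v_{>N_0}|\le1$, we have $|u|\le\|w\|_\infty+C_3\Lambda+1$. Where $|v_{>N_0}|>1$, we have $|v|\lesssim\Lambda|v_{>N_0}|^{q/2}$. We apply Lemma~\ref{nonlin}(1) in each region and use \eqref{vq}. For $N\geq N_0$, this gives
\begin{align}
\|F_{\lambda_N}(u)-F_{\lambda_N}(w)\|_{L^1_tL^2_x}&\lesssim\Lambda^{-1}\mu+\Lambda N^{1/4}\|v_{>N_0}\|_{L^q_{t,x}}^{q/2}\nonumber\\
&\lesssim N_0^{-1}+N^{1/2}N_0^{-1}\big(N_0^{-2}+\Gamma\big)^{1/2}.\label{diff}
\end{align}
By Lemma~\ref{nonlin}(1) and \eqref{wreg}, we also have
$$\|P_{>N/4}F_{\lambda_N}(w)\|_{L^1_tL^2_x}\lesssim N^{-1}\|\nabla F_{\lambda_N}(w)\|_{L^1_tL^2_x}\lesssim N^{-1}.$$
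Adding these estimates, dividing by $N$, and summing over $N\geq N_0$ yields
$$\Gamma\lesssim N_0^{-2}+N_0^{-3/2}\big(N_0^{-2}+\Gamma\big)^{1/2}.$$
Since $\Gamma$ is finite, $\Gamma\lesssim N_0^{-2}$. Returning to \eqref{P} and \eqref{diff}, we conclude that
\begin{equation}\label{two}
\|F_\lambda(u)-F_\lambda(w)\|_{L^1_tL^2_x}\lesssim N_0^{-1},\qquad\|F^\lambda(u)\|_{L^1_{t,x}}\le\PP\lesssim N_0^{-2}.
\end{equation}

\emph{Step 3: The estimate for $v$.} Since $e^{4C_0\lambda^2}=N_0$, \eqref{growth} and \eqref{wreg} give
\begin{equation}\label{wtail}
\|F^\lambda(w)\|_{L^1_{t,x}}\lesssim e^{-8C_0\lambda^2}\int_{I_0}e^{9C_0\|w\|_\infty^2}\,dt\lesssim N_0^{-2}.
\end{equation}
We estimate $v_{\le N_0}$ using the Duhamel formula, Bernstein, \eqref{two}, and \eqref{wtail}. We estimate $v_{>N_0}$ using the $H^1$ bounds on $u$ and $w$. For $t\in J$, this gives
\begin{align*}
\|v(t)\|_2\le{}&\|v(t_1)\|_2+\|F_\lambda(u)-F_\lambda(w)\|_{L^1_tL^2_x}\\
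&+CN_0\|F^\lambda(u)-F^\lambda(w)\|_{L^1_{t,x}}+CN_0^{-1}\\
\le{}&\|v(t_1)\|_2+C_4N_0^{-1}.
\end{align*}
Here $C_4$ is independent of $\Lambda$, and $N_0^{-1}\le\mu/\Lambda$. Taking $\Lambda\geq2C_4$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Global existence.} Let $u$ be the maximal-lifespan solution given by Theorem~\ref{lwp}. It is bounded in $H^1$ by the conservation laws. Suppose its lifespan has a finite right endpoint $T$.

By Rellich's theorem, there are times $t_n\nearrow T$ and $\phi\in H^1$ such that $u(t_n)\to\phi$ in $L^2$. Let $w$ be the solution on a neighborhood of $T$ with $w(T)=\phi$. Then $\|u(t_n)-w(t_n)\|_2\to0$. Applying Theorem~\ref{stab} on $J=[T-\tau,t_n]$ and letting $n\to\infty$, we find that $u=w$ on $[T-\tau,T)$. Thus $w$ extends $u$ beyond $T$, a contradiction. The left endpoint is treated in the same way.

\emph{Continuity of the flow.} Suppose $u^n_0\to u_0$ in $H^1$. The energies converge, so the solutions $u^n$ are uniformly bounded in $H^1$. Cover $[-T,T]$ by finitely many of the intervals that Theorem~\ref{stab} provides for $w=u$. This shows that $u^n\to u$ in $C([-T,T];L^2)$.

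If $t_n\to t$, it follows that $u^n(t_n)\to u(t)$ strongly in $L^2$ and weakly in $H^1$. The kinetic and potential energies are both lower semicontinuous under this convergence, and their sum converges. So each of them converges, and $u^n(t_n)\to u(t)$ in $H^1$. This proves convergence in $C([-T,T];H^1)$.

\emph{Regularity.} We differentiate in time, as in Kato \cite{Ka}. By Trudinger's inequality, $F(u)\in L^\infty_{loc}(\R;L^2)$. If $u_0\in H^2$, the Duhamel formula therefore gives $\|u(s)-u_0\|_2\lesssim_u|s|$ for $|s|\le1$. Applying \eqref{gron} to $u$ and $u(\cdot+s)$ shows that $\partial_tu\in L^\infty_{loc}(\R;L^2)$. By the equation, $u\in L^\infty_{loc}(\R;H^2)$. In particular, $u$ is bounded on compact time intervals.

When $f$ is smooth, we have the Moser estimates $\|F(u)\|_{H^k}\le C_k(\|u\|_\infty)\|u\|_{H^k}$. Together with Gronwall's inequality, they show in the usual way that $H^k$ regularity persists for every $k\geq2$. Smoothness in time then follows from the equation.
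\end{proof}

\section{Weak solutions}\label{S7}
Let $u$ be a weak solution on an open interval $I$. Then $\partial_tu\in L^1_{loc}(I;H^{-2})$. After modification on a null set of times, $u$ is continuous in $L^2$, is weakly continuous in $H^1$, and satisfies the Duhamel formula in $H^{-2}$. We first treat the case of small oscillation in $H^1$.

\begin{lemma}\label{osc}
There exists $\eta_1>0$ with the following property. If $J\subset I$ is an interval with $|J|\le1$, and $u(t)\in B(\phi,\eta_1)$ for some $\phi\in H^1$ and all $t\in J$, then $u$ is a solution on $J$.
\end{lemma}
\begin{proof}
Choose $R$ so that $\|\phi_{>R}\|_{H^1}+\omega_R(\phi)\le\eta_1$. Then $u(t)$ is within $2\eta_1$ in $H^1$ of the bounded function $\phi_{\le R}$. If $\eta_1$ is small, Trudinger's inequality shows that $e^{C_0|u|^2}$ is bounded in $L^{4q}(M)$, uniformly on $J$.

By \eqref{growth}, $F(u)$ is therefore bounded in $W^{1,s}$, where $\frac1s=\frac12+\frac1{4q}$. This space embeds in $H^{1-1/(2q)}$. Now \eqref{str} and Bernstein give
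$$\|u_N\|_{L^q_tL^\infty_x}\lesssim_\phi N^{-3/(2q)},$$
so $[u]\in L^q(J)$.

Since $\omega_R(u(t))\lesssim\eta_1$, Lemma~\ref{loglemma} shows that $e^{C_0\|u\|_\infty^2}\in L^1(J)$. Hence $F(u)\in L^1(J;H^1)$, and the Duhamel formula gives $u\in C(J;H^1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weak}]
Let $\Sigma\subset I$ be the set of times that have no neighborhood on which $u$ is a solution. This set is relatively closed, and we must show that it is empty. Suppose it is not, and put $\eta=\min(\eta_0,\eta_1/3)$.

By weak continuity, the set $\{t\in\Sigma:u(t)\in B(\phi,\eta)\}$ is closed in $\Sigma$ for each $\phi\in H^1$. Since $H^1$ is separable, countably many such sets cover $\Sigma$. By the Baire category theorem, there exist $\phi\in H^1$, $t_0\in\Sigma$, and an open interval $J\ni t_0$ such that
$$u(t)\in B(\phi,\eta)\quad\text{for all }t\in J\cap\Sigma.$$
We shrink $J$ so that $|J|\le\min(1,\tau)$, where $\tau$ is given by Theorem~\ref{lwp} for $\phi$ and $\eta$.

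Let $t\in J\setminus\Sigma$. The component of $I\setminus\Sigma$ containing $t$ has an endpoint $t_1\in J\cap\Sigma$ between $t$ and $t_0$. On this component $u$ is a solution. By Theorem~\ref{main}, it agrees there with a global solution $U$. Continuity in $L^2$ gives $U(t_1)=u(t_1)\in B(\phi,\eta)$. By Theorem~\ref{lwp}, it follows that $u(t)=U(t)\in B(\phi,3\eta)$.

Thus $u$ takes values in $B(\phi,\eta_1)$ on all of $J$. By Lemma~\ref{osc}, $u$ is a solution on $J$. This contradicts $t_0\in\Sigma$.
\end{proof}

\end{document}
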